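\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\title[Ohm's law for the Manhattan pinball]
{Ohm's law and the localization length of the Manhattan pinball at every mirror density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\Cross}{\mathrm{Cross}}

\begin{document}

\begin{abstract}
We study the Manhattan pinball at an arbitrary mirror density $p\in(0,1)$. We prove that the expected number of trajectories crossing a square of side $L$ is at most $L^{o(1)}$, which is the Ohmic bound up to a subpolynomial factor, and that the mean square displacement is at most $t^{1+o(1)}$. On the cylinder of circumference $2n$ we deduce that the localization length is at most $n^{2+o(1)}$. This is the exponent conjectured by Li, who proved the bound $O(n^{10})$. For $N^{1-o(1)}$ values of $n$ in every interval $[N,2N]$ we obtain $n^{1+o(1)}$, which is optimal unless the planar model is exponentially localized. The proof represents the open trajectories by a Markov chain and bounds the conductance of that chain by a planar area identity.
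\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the Manhattan pinball a ray follows the one-way streets of the square lattice and is turned by randomly placed mirrors. The model is the classical counterpart of a quantum network in symmetry class C, whose mean conductance is, up to a factor of two, the mean number of trajectories crossing the sample~\cite{BCC,BOC}. It is expected to localize at every positive mirror density. This is known only for densities above $\frac12-\varepsilon_0$~\cite{LiM}.

Our main result is that transport is at most diffusive, up to subpolynomial factors, at every density. We then use this to control the cylinder.

\emph{The model.} Odd rows of $\Z^2$ point east and even rows point west. Even columns point north and odd columns point south. Fix $p\in(0,1)$ and let each vertex carry a mirror independently with probability $p$. A ray moving along the orientation turns at a mirror and goes straight otherwise. Thus each vertex pairs its two incoming edges with its two outgoing edges, and the edges are partitioned into oriented \emph{trajectories}. To \emph{flip} a vertex is to replace its pairing by the other one. The same rules define the model on the cylinder $\cC_n=\Z\times(\Z/2n\Z)$.

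The planar law is invariant under translations by $2\Z^2$, quarter turns about points of $(\frac12,\frac12)+2\Z^2$, and half turns about face centres. It is also invariant under reflection in a line $y\in\Z+\frac12$ followed by reversal of all arrows.

We view trajectories as polygonal curves. An \emph{arc} is a piece of a trajectory that runs over no segment twice, and two arcs are \emph{non-overlapping} if they have no segment in common. Let $N(z,r)$ be the largest number of non-overlapping arcs of diameter at least $r$ that meet the closed disc $B(z,r)$. Put
\[
 \Phi(L)=\exp\sqrt{\log L\,\log\log L}=L^{o(1)},\qquad L\ge16 .
\]

\paragraph{The plane.}

\begin{theorem}[Ohm's law]\label{thm:ohm}
Fix $p\in(0,1)$. There is $C=C(p)<\infty$ such that, for all $z\in\R^2$ and $L\ge16$,
\[
 \E N(z,L)\le\Phi(L)^C .
\]
\end{theorem}

In particular the mean number of trajectories crossing an $L\times L$ square is at most $\Phi(L)^C$, and a ray entering a half-plane reaches depth $L$ with probability at most $L^{-1+o(1)}$.

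\begin{cor}[Diffusive upper bound]\label{cor:msd}
Let $x_j$ be the position after $j$ steps of a ray started on a given edge. Then, for $t\ge16$,
\[
 \E\max_{j\le t}|x_j-x_0|^2\le t\,\Phi(t)^{C}.
\]
\end{cor}

\paragraph{The cylinder.}
A \emph{block} of length $\ell$ consists of $\ell$ consecutive columns of $\cC_n$. It is \emph{traversed} if a trajectory enters through one end and next leaves through the other. Define the \emph{localization length} $\xi(n)$ as the least even $\ell$ for which the block of columns $1,\dots,\ell$ is traversed with probability at most $\frac12$. Disjoint blocks are independent, so
\[
 \Prob\bigl(\text{some trajectory through column $0$ leaves }[-M,M]\times(\Z/2n\Z)\bigr)\le 6\cdot2^{-M/\xi(n)} .
\]

\begin{theorem}[Cylinder localization]\label{thm:cyl}
Fix $p\in(0,1)$. There are $C=C(p)$ and $n_*=n_*(p)$ with the following properties.
\begin{enumerate}
\item[(a)] $\xi(n)\le n^2\Phi(n)^C$ for every $n\ge n_*$.
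\item[(b)] For every $N\ge n_*$, at least $N\Phi(N)^{-C}$ integers $n\in[N,2N]$ satisfy $\xi(n)\le n\,\Phi(n)^C$.
\end{enumerate}
\end{theorem}

To see that these exponents are sharp, we recall a dichotomy of Li. Let $\Cross(m,h)$ be the event that a trajectory crosses $\{1,\dots,m\}\times\{1,\dots,h\}$ between its bottom and top sides, in either direction.

\begin{prop}[{\cite[Proposition~1.3]{Li}}]\label{prop:li}
There are universal $c_0,c,C>0$ such that the following holds. If $\Prob(\Cross(100h,h))\le c_0$ for some $h>100$, then for $m\ge Ch$ the probability that some trajectory through $[-1,1]^2$ leaves $[-m,m]^2$ is at most $e^{-cm/h}$.
\end{prop}

So either the planar model is exponentially localized, or
\begin{equation}\label{eq:cross}
 \Prob(\Cross(100h,h))>c_0\qquad\text{for all }h>100 .
\end{equation}
In the second case the exponent $0$ in Theorem~\ref{thm:ohm} is exact. A rotated rectangle with $h\approx n/100$ fits in $\cC_n$, so $\xi(n)\ge c'n$ as well, and the exponent $1$ in part (b) is exact.

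We do not prove that all planar trajectories are closed, and we do not obtain the bound in (b) for every $n$. The only obstacle to the latter is a lower bound on the probability $z_n$ of Section~\ref{sec:barriers}.

\emph{Earlier work.} The localization length on the cylinder is discussed by Spencer~\cite{Sp}. Li~\cite{Li} proved $\xi(n)=O(n^{10})$ and conjectured the exponent $2$ under \eqref{eq:cross}. Ryan~\cite{Ry} treated the regime $p\le C/n$. Gu and Hao~\cite{GH} give a finite-size criterion for planar confinement together with certified numerics. Below the range of~\cite{LiM}, we know of no earlier bound on the number of crossing trajectories that improves on the trivial $O(L)$. For the Lorentz mirror model see~\cite{KS,EGH}.

Several of our tools are classical. For equal weights, the Markov chain of Section~\ref{sec:markov} comes from the BEST theorem~\cite{BEST,HLT}. The weighted determinant identity is the one behind the random walk description of the Burau representation~\cite{LTW}. The switching map is Fomin's~\cite{Fo}. The area identity is a discrete form of the determinant relation for planar conductors~\cite{Mi}, where positivity of the Jacobian is due to Alessandrini and Nesi~\cite{AN}. Lemma~\ref{lem:flat} is in the spirit of~\cite{AB}, and bridges go back to~\cite{HW}. Gluing a crossing to its mirror image and switching at a winding barrier are ideas of~\cite{Li}.

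The proof runs as follows. Given the edges that they occupy, the open trajectories of a square have the exit law of a Markov chain, and their number concentrates. Large closed trajectories can be added to these edges at a logarithmic cost each, and there are few of them. The resulting flow has a stream function bounded by the number of arcs at a much smaller scale. By the area identity, two large families of trajectories then cannot cross each other. If many trajectories cross the square, they must therefore split into many disjoint bands, which Reimer's inequality makes unlikely. This gives a recursion for $\E N(z,L)$. On the cylinder, Theorem~\ref{thm:ohm} reduces the multiplicities in the barrier construction and in the surgery to $n^{o(1)}$.

\section{Arcs, squares and switching}\label{sec:arcs}

Constants depend only on $p$, and $A\lesssim B$ means $A\le CB$. Fix a large $L$ and put $k=\log L$. An event is \emph{negligible} if its probability is at most $L^{-20}$. All our counts are at most $L^{10}$, so negligible events contribute at most $1$ to their expectations. Set
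\[
 g(r)=1+\sup\{\E N(z,s):z\in\R^2,\ 1\le s\le r\},
\]
with $g(r)=1$ for $r<1$. In the definition of $N(z,s)$ the arcs may be shortened to diameter exactly $s$, and they then lie in $B(z,2s)$. Hence $N(z,s)\lesssim s$, and $N(z,s)$ depends only on the vertices in $B(z,2s+1)$.

\begin{lemma}\label{lem:tail}
There is $C$ such that, with $\Gamma(r)=Ck^2g(r)$, we have $\Prob(N(z,s)>\Gamma(s))\le L^{-40}$ for all $z$ and $1\le s\le L$.
\end{lemma}

\begin{proof}
Let $K=C'k$ with $C'$ large. The claim is trivial for $s\le K$. Otherwise put $s'=s/K$, and call $y\in s'\Z^2$ bad if $N(y,s')>g(s)/\varepsilon$. This has probability at most $\varepsilon$, with dependence range $6s'$. Join two grid points at distance at most $2s'$. For small $\varepsilon$ and large $C'$, a count of self-avoiding paths shows that, with probability at least $1-L^{-40}$, no path of $K/4$ bad points lies in $B(z,3s)$. On that event each arc of diameter $s$ in $B(z,2s)$ meets $B(y,s')$ for one of $O(K^2)$ good points $y$. So $N(z,s)\lesssim K^2g(s)$.
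\end{proof}

Call a configuration \emph{regular} if $N(z,s)\le\Gamma(s)$ for all lattice points $z$ near the region under study and all dyadic $s\le L$. Our regions have area at most $L^{10}$, so irregularity is negligible. In a regular configuration, for $\frac14\le s\le L$, a family of non-overlapping arcs of diameter at least $s$ meeting a disc of radius $t\ge s$ has $O((t/s)^2\Gamma(s))$ members. A flip changes each $N(z,s)$ by at most $2$.

Put $\delta=10^{-3}$. An open square $Q$ of any orientation, with one side designated as left, is \emph{admissible} if its centre is in $(\frac12,\frac12)+2\Z^2$, its side $s$ is at least $10/\delta$, its boundary contains no vertex, and its corners lie on no edge. A \emph{chord} is an arc that runs inside $Q$ from a point of $\partial Q$, its \emph{source}, to another, its \emph{sink}. A chord is \emph{crossing} if it runs from the left side to the right side and its endpoints are at distance at least $\delta s/10$ from the corners. Let $X_Q$ be the number of crossing chords, and $X_Q(\alpha)$ the number contained in an arc $\alpha$. Note that $\E X_Q\lesssim g(s)$.

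\begin{lemma}[From arcs to squares]\label{lem:flat}
For $z\in\R^2$ and $r\ge1$ there are families $\cQ_j$, $1\le2^j\le r$, of admissible squares of side at most $r$, with $|\cQ_j|\lesssim(r/2^j)^2$, such that every arc $\alpha\subset B(z,2r)$ of diameter $r$ satisfies
\begin{equation}\label{eq:flat}
 1\lesssim\sum_j(2^j/r)^3\sum_{Q\in\cQ_j}X_Q(\alpha)+\frac{\operatorname{length}(\alpha)}{r^3}.
\end{equation}
Consequently $g(R)\lesssim1+\sup\E X_Q$, the supremum being over admissible squares of side at most $R$.
\end{lemma}

\begin{proof}
Trim an arc so that its endpoints realize its diameter $d$, and choose coordinates in which they are $(0,0)$ and $(d,0)$. The arc then lies in $[0,d]\times[-\frac{\sqrt3}2d,\frac{\sqrt3}2d]$. Call it flat if its vertical extent is at most $(1-\delta)d$.

If it is not flat, its highest and lowest points are at distance at least $d/8$ from the horizontal axis. Cutting there gives three arcs of diameters at least $d/8$, $(1-\delta)d$ and $d/8$. The cubes of these numbers sum to at least $d^3$.

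Fix a large constant $d_0$. Starting from $\alpha$, trim and cut until every piece is flat or has diameter less than $d_0$. This terminates, since every new piece has length at least $d_0/8$. The cubes of the final diameters sum to at least $r^3$, and the pieces of diameter less than $d_0$ contribute at most $d_0^2\operatorname{length}(\alpha)$.

A flat piece lies in a $d\times(1-\delta)d$ rectangle and joins its short sides. It therefore contains a crossing chord of the concentric square of side $(1-\delta/2)d$. This remains true if the centre and the side are changed by $\delta d/100$ and the angle by $\delta/100$. A net of $O((r/2^j)^2)$ admissible squares thus serves for all flat pieces with $d\in[2^j,2^{j+1})$ and $d\ge d_0$. This proves \eqref{eq:flat}. For the last claim, sum over non-overlapping arcs, whose total length is $O(r^2)$, and take expectations.
\end{proof}

The \emph{loop erasure} $\LE(\gamma)=(w_1,w_2,\dots)$ of a chord $\gamma$ is defined as usual: $w_1$ is the first vertex of $\gamma$, and $w_{i+1}$ is the vertex following the last visit to $w_i$. With the first and last segments of $\gamma$ it forms a simple curve from source to sink. The same definitions apply in a block of $\cC_n$. Write $\gamma_a$ for the chord with source $a$.

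\begin{lemma}[Switching]\label{lem:switch}
Fix sources $a\ne b$. On the event that $\gamma_b$ visits a vertex of $\LE(\gamma_a)$, flip the first such vertex in the order of $\LE(\gamma_a)$. This map is an involution of the event. It exchanges the sinks of $\gamma_a$ and $\gamma_b$, leaves all other chords unchanged, and changes probabilities by a bounded factor.
\end{lemma}

\begin{proof}
Let $w_i$ be the vertex. It has only two passages, so each of the two chords visits it once, and the flip exchanges their tails. Both tails avoid $w_1,\dots,w_{i-1}$. Hence the loop erasure of the new $\gamma_a$ still begins with $w_1,\dots,w_i$, and $w_i$ is the first of these vertices on the new $\gamma_b$.
\end{proof}

The \emph{degree} of a crossing chord $\gamma$ of $Q$ is the number of other crossing chords that visit $\LE(\gamma)$. Let $Z_D$ be the number of crossing chords of degree at most $D$.

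\begin{lemma}[Separation]\label{lem:sep}
For integers $D,m\ge1$,
\[
 \Prob(Z_D>4mD)\le\Prob(X_Q\ge D)^m .
\]
\end{lemma}

\begin{proof}
Order the crossing chords by their sources. If $Z_D>4mD$, we can choose $m+1$ chords of degree at most $D$ with at least $3D$ crossing chords between consecutive ones. Let $\pi_0,\dots,\pi_m$ be their loop erasures. In the $i$th gap at least $D$ chords avoid both $\pi_{i-1}$ and $\pi_i$, and so lie above the first and below the second. The loop erasure of any one of them separates $\pi_{i-1}$ from $\pi_i$. Hence the regions below $\pi_0,\dots,\pi_m$ are nested, and the $m$ groups of chords use disjoint sets of vertices.

Each group certifies the event $\{X_Q\ge D\}$, which therefore occurs disjointly $m$ times. Apply Reimer's inequality $\Prob(A\mathbin{\square}B)\le\Prob(A)\Prob(B)$, valid for all events of a finite product space~\cite{Re}.
\end{proof}

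\section{A Markov chain for the open trajectories}\label{sec:markov}

A \emph{network} is a finite directed graph in which each vertex has one or two incoming edges and equally many outgoing edges. Source edges have no tail vertex and sink edges have no head vertex. At each vertex $v$ with two passages choose one of the two pairings, independently, with probabilities $\theta_v$ and $1-\theta_v$, where $\theta_v\in[0,1]$.

Let $P_\omega(e,e')$ be the indicator that $e'$ follows $e$, and put $T=\E P_\omega$. This is the transition matrix of a Markov chain on the edges, stopped at the sinks. Rows of non-sinks and columns of non-sources sum to one. So if $G=(I-T)^{-1}=\sum_jT^j$ exists, then
\begin{equation}\label{eq:once}
 \sum_{b\text{ source}}G(b,e)=1\qquad\text{for every edge }e .
\end{equation}

\begin{lemma}\label{lem:markov}
Suppose that with positive probability there is no closed trajectory, and condition on this event. Then $G$ exists, and the path from a source $a$ ends at a sink $z$ with probability $G(a,z)$. If $K$ is the number of paths from a set $A$ of sources to a set $B$ of sinks and $\mu=\E K$, then
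\[
 \E e^{K/9}\le e^{2\mu/9}.
\]
\end{lemma}

\begin{proof}
The $2\times2$ block of $T$ at $v$ depends on $\theta_v$ through a matrix of rank one. So every minor of $I-T$ is affine in each $\theta_v$, and it equals the expectation of the same minor of $I-P_\omega$. Now $\det(I-P_\omega)$ is the indicator that there is no closed trajectory. The $(a,z)$ entry of the adjugate of $I-P_\omega$ is the indicator that, in addition, the path from $a$ ends at $z$. Cramer's rule gives the first two claims.

Follow the paths from $A$ one after another, revealing each vertex when it is first reached. Revealing $v$ sets $\theta_v$ to $0$ or $1$, so the first part applies at every step. Let $\mu$ now be the conditional mean of $K$, and let $y$ be the conditional probability that the current path ends in $B$. Let $f$ be the number of completed paths that ended in $B$.

Suppose the current path, from $a$, reaches a new vertex with two passages along $e$, and let $e'$ be the other incoming edge. Put $U(\cdot)=\sum_{z\in B}G(\cdot,z)$. By the resolvent identity, revealing the vertex changes $U$ by $c\,(G(\cdot,e)-G(\cdot,e'))$, where the scalar $c$ depends on the outcome. We have $G(a,e)=1$ and $G(b,e)=0$ for the other sources. Therefore
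\[
 \Delta y=c\bigl(1-G(a,e')\bigr),\qquad
 \Delta\mu=c\Bigl(1-\sum_{b\in A}G(b,e')\Bigr).
\]
By \eqref{eq:once}, $\Delta\mu=\rho\,\Delta y$ with a predictable $\rho\in[0,1]$.

Put $\Psi=2\mu-f-y^2$, with $y=0$ between paths. At a revelation, $\Delta\Psi=2(\rho-y)\Delta y-(\Delta y)^2$. So $|\Delta\Psi|\le3|\Delta y|$ and the conditional mean of $\Delta\Psi$ is $-\E(\Delta y)^2$. Since $e^x\le1+x+x^2$ for $|x|\le1$, the conditional mean of $e^{\Delta\Psi/9}$ is at most $1$. Completing a path leaves $\Psi$ unchanged, and starting one cannot increase it. Thus $e^{\Psi/9}$ is a supermartingale that starts at $e^{2\mu/9}$ and ends at $e^{K/9}$.
\end{proof}

Let $Q$ be admissible with side at most $L$, and let $1\le r\le L$. Delete the closed trajectories contained in $Q$ that have diameter at most $r$. The remaining edges and pieces of edges in $Q$ form a network $\cG$. Its chain turns with probability $p$ at every vertex where both passages remain.

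For intervals $I,J\subset\partial Q$, let $S(I,J)$ be the sum over sources in $I$ of the probability that this chain exits in $J$. Let $K(I,J)$ be the number of chords from $I$ to $J$. Finally, let $\nu$ be the number of closed trajectories contained in $Q$ with diameter greater than $r$.

\begin{prop}\label{prop:marks}
Outside a negligible event, for all intervals $I,J$,
\[
 K(I,J)\le2S(I,J)+Ck(\nu+1).
\]
\end{prop}

\begin{proof}
Fix a set $\mathfrak m$ of edges inside $Q$. Condition on the family of closed trajectories in $Q$ that avoid $\mathfrak m$, delete them, and cut each edge of $\mathfrak m$ into a sink and a source. The pairings at the vertices that retain both passages are then independent, conditioned on the absence of closed trajectories in the cut network.

By Lemma~\ref{lem:markov}, the number of paths from $I$ to $J$ in that network exceeds twice its conditional mean by $x$ with probability at most $e^{-x/9}$. This mean is at most the corresponding quantity for the uncut chain, since cutting only kills the chain.

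There are $O(L^4)$ essentially different pairs of intervals and at most $(CL^2)^j$ sets $\mathfrak m$ of size $j$. With $x=Ck(|\mathfrak m|+1)$, the bounds therefore hold simultaneously outside a negligible event. Now let $\mathfrak m$ contain one edge of each of the $\nu$ large closed trajectories. The deleted trajectories are then exactly the small ones, and no chord meets $\mathfrak m$.
\end{proof}

\section{The planar inequality}\label{sec:planar}

A \emph{stream function} for $\cG$ is a function $h$ on the faces such that $h(\text{left of }e)-h(\text{right of }e)$ is $1$ for $e\in\cG$ and $0$ for the deleted edges. The next proposition is deterministic.

\begin{prop}\label{prop:planar}
Suppose $\cG$ has a stream function with $|h|\le M$. If $I_1,I_2,I_3,I_4$ partition $\partial Q$ into intervals in counterclockwise order, then
\[
 \min\{S(I_4,I_2),\,S(I_1,I_3)\}\lesssim M+1 .
\]
\end{prop}

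We use Floater's version~\cite{Fl} of Tutte's theorem~\cite{Tu}. Take a triangulation of a polygonal disc. Place its boundary vertices, in order, at the vertices of a strictly convex polygon, and place each inner vertex at a convex combination of its neighbours with positive weights. Then the piecewise linear extension is injective. The weights need not be symmetric.

\begin{proof}
\emph{Step 1: an auxiliary planar flow.} Let $W$ be the plane graph formed by $\partial Q$ and the part of the lattice inside $Q$, with the corners of $Q$ as additional vertices. Its inner faces are convex. We may assume that each $I_j$ contains a vertex of $W$.

Shift $h$ so that $1\le h\le H:=2M+1$ on inner faces, and put $h=0$ outside $Q$. Orient $\partial Q$ counterclockwise, and give each edge the weight $c(e)=h(\text{left})-h(\text{right})\ge0$. Inflow equals outflow at every vertex. Define
\[
 \cL f(v)=\sum_{e:\,v\to w}c(e)\bigl(f(w)-f(v)\bigr).
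\]
The component $W_0$ of the positive-weight graph that contains $\partial Q$ is strongly connected. On $W_0$, let $u_1$ be $0$ on $I_4$ and $1$ on $I_2$, with $\cL u_1=0$ at all other vertices. Let $u_2$ be $0$ on $I_1$ and $1$ on $I_3$, with $\cL u_2=0$ elsewhere. Put $u=(u_1,u_2)$ and
\[
 F_1=\sum_{v\in I_4}\cL u_1(v)=-\sum_{v\in I_2}\cL u_1(v),\qquad
 F_2=\sum_{v\in I_1}\cL u_2(v)=-\sum_{v\in I_3}\cL u_2(v).
\]
Summation by parts gives
\begin{equation}\label{eq:energy}
 \sum_{e:\,v\to w}c(e)\bigl(u_i(w)-u_i(v)\bigr)^2=2F_i .
\end{equation}

\emph{Step 2: faces have nonnegative area.} The function $u_1$ is nondecreasing along $I_1$. Indeed, suppose that $v$ precedes $w$ and $u_1(v)>u_1(w)$. By the maximum principle there is a path from $v$ to $I_2$ on which $u_1\ge u_1(v)$, and a path from $w$ to $I_4$ on which $u_1\le u_1(w)$. These paths are disjoint and their endpoints interlace, which is impossible. The other three intervals are treated in the same way. So the boundary values of $u$ lie in weak counterclockwise order on $\partial[0,1]^2$.

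Perturb these values to the vertices of a strictly convex polygon. Triangulate each face from a new central vertex, and add weight $\varepsilon$ to every edge in both directions. By Floater's theorem the resulting harmonic map gives each face a positive signed area. Let the perturbations tend to zero along a subsequence. The limit satisfies $\cL u=0$ at all inner vertices and agrees with $u$ on $W_0$. We have thus extended $u$ to $W$ so that the signed areas $\mathcal A(F)$ of the polygons $u(\partial F)$ satisfy
\begin{equation}\label{eq:areas}
 \mathcal A(F)\ge0,\qquad \sum_F\mathcal A(F)\le1 .
\end{equation}

\emph{Step 3: the area identity.} Split the outer face into sectors, one for each boundary edge. Define an $\R^2$-valued function $V$ on inner faces and sectors by
\[
 V(\text{left of }e)-V(\text{right of }e)=c(e)\,u(\text{head of }e).
\]
This is consistent because $\cL u=0$ at inner vertices. For a face or sector $F$ incident to $v$, put
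\[
 P(v,F)=V(F)-h(F)u(v).
\]
Going counterclockwise around $v$, the value of $P$ does not change across an incoming edge, and it increases by $c(e)(u(w)-u(v))$ across an outgoing edge $e:v\to w$. Along a side of $F$ from $v$ to $w$, it changes by $-h(F)(u(w)-u(v))$.

Thicken each vertex of $W$ to a small polygon and each edge to a thin quadrilateral. With the shrunken inner faces these cells tile a disc, and the corners of the tiling are the pairs $(v,F)$. Map the corners by $P$ and add up the signed areas of the cells.
\begin{itemize}
\item A face cell has area $h(F)^2\mathcal A(F)$.
\item An edge cell has collinear corners, so its area is zero.
\item The cell of an inner vertex has at most two nonzero sides, so its area is zero.
\item The cell of a boundary vertex $v$ is a possibly degenerate triangle. One side has length at most $H|u(v^+)-u(v)|$, where $v^+$ is the next boundary vertex, and another has length at most $\sqrt2$. These triangles have total area at most $3H$.
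\end{itemize}
On the boundary of the disc, $P$ is constant along each sector and jumps by $-\cL u(v)$ at $v$. The jumps are vertical on $I_1\cup I_3$ and horizontal on $I_2\cup I_4$. The boundary therefore traces a rectangle with sides $F_1$ and $F_2$. Signed area is additive, so \eqref{eq:areas} gives
\[
 F_1F_2\le H^2+3H\le4H^2 .
\]

\emph{Step 4: back to the chain.} It remains to show that $S(I_4,I_2)\lesssim F_1$, since the same argument gives $S(I_1,I_3)\lesssim F_2$. Discard the components of $\cG$ without sources. On the others the chain is transient, because by the column sums a recurrent class would be a whole component. So \eqref{eq:once} holds.

For an edge $e$ of $\cG$ put $\varphi(e)=u_1(\text{head of }e)$. Let $U$ equal $\varphi$ on sinks and satisfy $U=TU$ elsewhere, and put $w=U-\varphi$. Write
\[
 \cD(f)=\sum_{e,e'}T(e,e')\bigl(f(e')-f(e)\bigr)^2 .
\]
By \eqref{eq:energy}, $\cD(\varphi)\le2F_1$. Since $w$ vanishes on sinks,
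\[
 2\langle w,(I-T)w\rangle=\cD(w)+\sum_{a\text{ source}}w(a)^2 .
\]
Off the sinks, $(I-T)w=T\varphi-\varphi$, and this vanishes on edges entering a vertex with one passage. Consider a vertex with incoming edges $i_1,i_2$ and outgoing edges $o_1,o_2$. There $\varphi(i_1)=\varphi(i_2)$ is the average of $\varphi(o_1)$ and $\varphi(o_2)$. So $T\varphi-\varphi$ takes the opposite values $\pm(p-\frac12)(\varphi(o_1)-\varphi(o_2))$ on $i_1$ and $i_2$. All four transition probabilities are at least $\min(p,1-p)$, so the Cauchy--Schwarz inequality gives
\[
 |\langle w,(I-T)w\rangle|\le\sum_v|w(i_1)-w(i_2)|\,|\varphi(o_1)-\varphi(o_2)|\lesssim\sqrt{\cD(w)\cD(\varphi)} .
\]
Hence $\cD(w)+\sum_aw(a)^2\lesssim F_1$. It follows that $\cD(U)\lesssim F_1$. Using \eqref{eq:energy} on the source edges, we also get $\sum_{a\in I_4}U(a)^2\lesssim F_1$.

Finally, $U$ is a martingale along the chain. By \eqref{eq:once}, the variances of its final value, summed over all starting sources, add up to $\cD(U)$. Since $U=1$ on the sinks in $I_2$,
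\[
 S(I_4,I_2)\le\cD(U)+\sum_{a\in I_4}U(a)^2\lesssim F_1 . \qedhere
\]
\end{proof}

\begin{cor}\label{cor:link}
Put $\Theta=Ck(\Gamma(r)+\nu)$ with $C$ large. Outside a negligible event, every partition of $\partial Q$ as above satisfies
\[
 \min\{K(I_4,I_2),\,K(I_1,I_3)\}\le\Theta .
\]
\end{cor}

\begin{proof}
By Propositions~\ref{prop:marks} and~\ref{prop:planar}, it suffices to find a stream function with $|h|\lesssim k\Gamma(r)$ in regular configurations. The full Manhattan lattice has the stream function $\mathbf 1_{x\text{ odd}}+\mathbf 1_{y\text{ odd}}$, where $(x,y)$ is the lower left corner of the face. Subtracting the winding numbers of the deleted trajectories gives a stream function for $\cG$.

Fix a face centre $z$. A deleted trajectory that winds around $z$ lies in $B(z,r)$. Cut it into consecutive arcs, ending an arc that starts at distance $\rho$ from $z$ when it first moves $\rho/2$ from its starting point. The last arc may be incomplete. Seen from $z$, each arc turns by at most $\pi/6$. So the absolute winding number is at most the number of complete arcs. By regularity, all deleted trajectories together have $O(\Gamma(r))$ complete arcs with $\rho$ in a given dyadic range, and there are $O(k)$ ranges.
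\end{proof}

\section{Closed trajectories and Ohm's law}\label{sec:ohm}

Keep the notation above, with $Q$ of side $s\le L$ and $1\le r\le s$.

\begin{prop}\label{prop:X}
$\E X_Q\lesssim k\,\E\Theta$.
\end{prop}

\begin{proof}
Write $X=X_Q$, and let $Y$ be the analogous number of chords from bottom to top. By the quarter-turn symmetry, $X$ and $Y$ have the same law. By Corollary~\ref{cor:link}, $\min(X,Y)\le\Theta$ outside a negligible event. With $\tau=\lceil4\E\Theta\rceil$ we get $\Prob(X\ge\tau,\,Y\ge\tau)\le\frac13$, and so $\Prob(X\ge\tau)\le\frac23$. Lemma~\ref{lem:sep} then shows that, outside a negligible event,
\begin{equation}\label{eq:ZD}
 Z_D\lesssim kD\qquad\text{for all }D\ge\tau .
\end{equation}

Number the sources and the sinks of the crossing chords from bottom to top, and let $\sigma$ be the permutation that matches them. For each $t$, the sets $\{i:i\le t<\sigma(i)\}$ and $\{i:\sigma(i)\le t<i\}$ have the same size. Apply Corollary~\ref{cor:link} with the left and right sides split just above the $t$th source and the $t$th sink. It shows that this size is at most $\Theta$. Hence $\sum_i|\sigma(i)-i|\le2\Theta X$. The number of inversions of $\sigma$ is at most this sum~\cite{DG}.

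Let $\Delta$ be the sum of the degrees of the crossing chords. It counts the ordered pairs of crossing chords to which Lemma~\ref{lem:switch} applies. If such a pair is not an inversion, the switch turns it into one and preserves $X$. Summing over pairs of sources, with the convention $0/0=0$, we obtain
\[
 \E[\Delta/X]\lesssim\E\bigl[\#\{\text{inversions}\}/X\bigr]\lesssim\E\Theta .
\]
For $D=\max\{\tau,\lceil2\Delta/X\rceil\}$ at least half of the crossing chords have degree at most $D$. So \eqref{eq:ZD} gives $X\le2Z_D\lesssim kD$. Take expectations.
\end{proof}

It remains to show that closed trajectories are much rarer than arcs.

\begin{lemma}\label{lem:loops}
With $\Gamma=\Gamma(s)$, we have $\E\nu\lesssim(s/r)^2\,k\,\Gamma^{11/12}$.
\end{lemma}

\begin{proof}
Let $Q'$ be admissible with side $s'\le s$, and let $\nu'$ be the number of closed trajectories that contain a crossing chord of $Q'$. We first prove
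\begin{equation}\label{eq:nuprime}
 \E\nu'\lesssim k\,\Gamma^{3/4}.
\end{equation}
Call a chord of $Q'$ \emph{long} if its endpoints are at distance at least $\delta s'/10$. There are $O(\Gamma)$ long chords in a regular configuration. Put $\ell=\lceil\Gamma^{1/4}\rceil$ and $D=\ell^2$. The closed trajectories with more than $\ell$ long chords contribute $O(\Gamma/\ell)$ to $\E\nu'$. Call the other closed trajectories \emph{short}.

A \emph{partner} of a crossing chord $\gamma$ is another chord that visits $\LE(\gamma)$ and crosses $Q'$ either from left to right or from bottom to top, with the same margin from the corners.

Suppose $\gamma_a$ lies on a short trajectory and has at least $D$ partners. At least $D/2$ of its partners $\gamma_b$ lie on other trajectories. Switching such a pair merges the short trajectory into the other one. Both new chords are long, and the new $\gamma_a$ is among the next $\ell$ long chords after the new $\gamma_b$. The expected number of pairs of long chords in this relation is $O(\ell\Gamma)$. By Lemma~\ref{lem:switch}, the expected number of such chords $\gamma_a$ is $O(\ell\Gamma/D)$.

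Now consider the crossing chords with fewer than $D$ partners. Every bottom-to-top crossing is a partner of every crossing chord. If $\Prob(X_{Q'}\ge D)\ge1-1/\ell$, then by the quarter-turn symmetry such chords exist with probability at most $1/\ell$, and they contribute $O(\Gamma/\ell)$. Otherwise Lemma~\ref{lem:sep} with $m=\lceil Ck\ell\rceil$ bounds their number by $O(k\ell D)$ outside a negligible event.

Altogether $\E\nu'\lesssim\Gamma/\ell+k\ell^3$, which is \eqref{eq:nuprime}.

Cover $Q$ by $O((s/r)^2)$ discs $B(z,r)$, and fix one. On each closed trajectory of diameter greater than $r$ that meets it, choose an arc of diameter $r$ in $B(z,2r)$ and apply \eqref{eq:flat}. Put $\eta=\Gamma^{-1/12}$. The families $\cQ_j$ with $2^j\ge\eta r$ contain $O(\eta^{-2})$ squares in all. By \eqref{eq:nuprime}, the trajectories that contain a crossing chord of one of them have expected number $O(\eta^{-2}k\Gamma^{3/4})$. For the remaining trajectories only the terms with $2^j<\eta r$ occur in \eqref{eq:flat}. Summing that inequality bounds their expected number by $O(\eta\Gamma+1)$. Both bounds are $O(k\Gamma^{11/12})$.
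\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ohm}]
Let $1\le R\le L$ and $\lambda\ge1$. For a square of side $s\le R$ take $r=\max(1,s/\lambda)$. Lemma~\ref{lem:flat}, Proposition~\ref{prop:X} and Lemma~\ref{lem:loops} give
\[
 g(R)\lesssim k^4g(R/\lambda)+k^5\lambda^2g(R)^{11/12}.
\]
Choose $\lambda=g(R)^{1/48}$. For large $L$ the last term can be absorbed whenever $g(R)\ge k^{121}$, and then
\begin{equation}\label{eq:rec}
 g(R)\le k^5\,g\bigl(R\,g(R)^{-1/48}\bigr).
\end{equation}
Put $G=g(L)$. We may assume $G\ge k^{242}$. Define $R_0=L$ and $R_{i+1}=R_i\,g(R_i)^{-1/48}$, and let $m$ be the first index with $g(R_m)<\sqrt G$. Iterating \eqref{eq:rec} gives $\sqrt G\le k^{5m}$. On the other hand $1\le R_{m-1}\le L\,G^{-(m-1)/96}$. Thus
\[
 \frac{\log G}{10\log k}\le m\le1+\frac{96k}{\log G},
\]
so $(\log G)^2\lesssim k\log k$. This proves the theorem for large $L$, and the remaining values are absorbed into $C$.
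\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:msd}]
To each edge attach the arc formed by its next $t$ steps, stopped after one full turn if the trajectory closes earlier. Each of these arcs overlaps at most $2t$ others. So at most $(2t+1)N(0,R)$ edges in $B(0,R)$ have an arc of diameter at least $R$. By translation invariance, a given edge has this property with probability $O(t\,g(R)/R^2)$. Multiply by $R^2$ and sum over dyadic $R\le t$.
\end{proof}

\section{Winding barriers}\label{sec:barriers}

In this section we assume \eqref{eq:cross}. A \emph{barrier} is a closed trajectory of $\cC_n$ that winds once around the cylinder and has horizontal width at most $200n$. A \emph{cut} of a path is a level $y\in\Z+\frac12$ that it crosses exactly once.

Fix a large constant $A$. Let $z_n$ be the probability that the trajectory through the edge $e_0=((0,0),(0,1))$ is a barrier that has a cut at level $\frac12$ and at most $\Phi(n)^A$ cuts in all.

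\begin{lemma}\label{lem:z}
If $A$ is large enough, then for all large $n$ and $N$,
\[
 z_n\gtrsim n^{-3},\qquad\sum_{n=N}^{2N}z_n\ge N^{-1}\Phi(N)^{-C}.
\]
\end{lemma}

\begin{proof}
Let $h$ be even and large. A \emph{bridge} of height $h$ is a path that starts with $e_0$, stays in the rows $1,\dots,h$, and ends with an edge $((x,h),(x,h+1))$. We call $x$ its displacement. By \eqref{eq:cross} and the half-turn symmetry, a rectangle of width $100h$ and height $h$ is crossed upwards with probability at least $c_0/2$. So the ray from $e_0$ forms a bridge of width at most $100h$ with probability at least $c/h$.

By Theorem~\ref{thm:ohm}, a ray entering a strip of $t\le h$ rows crosses it with probability at most $\Phi(h)^C/t$. A cut splits a bridge into two such crossings, which use disjoint rows. Hence the expected number of cuts, on the event that the ray forms a bridge, is at most
\[
 2+\sum_{t=1}^{h-1}\frac{\Phi(h)^{2C}}{t(h-t)}\quad\text{with the term $2$ weighted by }\Phi(h)^C/h,
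\]
the term $2$ accounting for the first and last edges. This is at most $\Phi(h)^{C'}/h$.

Let $b_h(x)$ be the probability that the ray forms a bridge of displacement $x$ and width at most $100h$ with at most $\Phi(h)^{C'+1}$ cuts. Markov's inequality gives $\sum_xb_h(x)\gtrsim1/h$. Reflection in the line $y=(h+1)/2$ followed by reversal shows that $b_h(x)=b_h(-x)$.

Two such bridges, with heights $h_1+h_2=2n$ and opposite displacements, concatenate to a barrier counted by $z_n$ if $A$ is large. Its probability is the product of theirs. For even $n$, the Cauchy--Schwarz inequality gives
\[
 z_n\ge\sum_{|x|\le100n}b_n(x)^2\gtrsim n^{-3}.
\]
For odd $n$, use two bridges of height $n-1$ followed by two vertices without mirrors.

For the second bound put $b=\sum_hb_h$, summing over even $h\in[N,2N]$. Then $\sum_xb(x)\gtrsim1$, and so
\[
 \sum_{h_1,h_2}\sum_xb_{h_1}(x)b_{h_2}(-x)=\sum_xb(x)^2\gtrsim1/N .
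\]
Each pair of bridges gives a barrier on $\cC_n$ with $n=(h_1+h_2)/2\in[N,2N]$. A barrier arises from at most $\Phi(n)^A$ pairs, because the pair is determined by one of its cuts.
\end{proof}

From now on take $L=n$ and write $\Gamma=\Gamma(n)\le\Phi(n)^C$. A disc of radius less than $n$ in $\cC_n$ is planar. So Lemma~\ref{lem:tail} and the notion of regularity apply on the cylinder at all scales up to $n/10$. Let $q_n$ be the probability that the block of columns $1,\dots,500n$ contains a barrier.

\begin{lemma}\label{lem:q}
For large $n$, $q_n\ge n^2z_n\Phi(n)^{-C}$.
\end{lemma}

\begin{proof}
Consider the $n^2$ translates of $e_0$ by $2\Z^2$ that lie in the middle $2n$ columns of the block. The expected number of them at which the translated event defining $z_n$ occurs is $n^2z_n$. Each barrier obtained in this way lies in the block and is counted at most $\Phi(n)^A$ times. A regular configuration has $O(\Gamma)$ barriers in the block. Hence $n^2z_n\lesssim\Phi(n)^A(\Gamma q_n+n^{-10})$. The last term can be absorbed, since $n^2z_n\gtrsim1/n$.
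\end{proof}

\section{Surgery and cylinder localization}\label{sec:surgery}

\begin{prop}\label{prop:surgery}
Assume \eqref{eq:cross}. For large $n$, $\xi(n)\lesssim nk\Gamma^3/q_n$.
\end{prop}

\begin{proof}
Let $\ell$ be an even integer close to $C_1nk\Gamma^3/q_n$, where $C_1$ is a large constant. Lemmas~\ref{lem:z} and~\ref{lem:q} give $\ell\le n^3$. Put $w=1000n$, and let $B_x$ be the block of columns $1,\dots,x$. Its left end has equally many sources and sinks. So if $B_x$ is traversed, it is traversed in both directions.

For $2w\le x\le\ell$, let $F_x$ be the event that the configuration is regular, $B_x$ is traversed, and the last $w$ columns of $B_x$ contain a barrier. We claim that
\begin{equation}\label{eq:sum}
 \sum_x\Prob(F_x)\lesssim nk\Gamma^3 .
\end{equation}

\emph{The surgery.} On $F_x$ choose, by a fixed rule, a left-to-right chord $\gamma_a$ of $B_x$, a right-to-left chord $\gamma_b$, and a barrier $W$ in the last $w$ columns. Since $W$ winds around the cylinder, every path between the two ends of $B_x$ meets it.

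First flip the first vertex $u$ of $\LE(\gamma_a)$ that lies on $W$. This inserts $W$ into $\gamma_a$. It does not change $\gamma_b$ or $\LE(\gamma_a)$, and $W$ becomes the loop erased at $u$.

Now $\gamma_a$ visits $\LE(\gamma_b)$, so Lemma~\ref{lem:switch} applies with the roles of $a$ and $b$ exchanged. The vertex $v$ that it flips comes no later than the first vertex of $\LE(\gamma_b)$ on $W$. Hence $v$ lies in the last $w$ columns.

In the resulting configuration $\omega'$, the chord from $a$ returns to the left end, and its rightmost column $x^*$ satisfies $x-w<x^*\le x$. The chord from $b$ meets it at $v$. The two flips change the probability by a bounded factor. They also preserve the bounds given by regularity, up to constants.

\emph{Counting preimages.} Fix $\omega'$. We count the pairs consisting of an $x$ and a configuration in $F_x$ that lead to it.

The trajectory entering at $a$ reaches distance at least $n$ from the left end, so there are $O(\Gamma)$ choices for $a$. This choice determines $x^*$, and $x$ lies in $[x^*,x^*+w)$.

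Given $x$, the chord from $b$ has diameter at least $t=x-x^*+\frac12$. Distinct chords do not overlap, and they all start on a circle of length $2n$. So there are $O(\Gamma n/\min(t,n))$ choices for $b$. Summing over $x$ gives $O(\Gamma nk)$ pairs $(x,b)$.

The triple $(x,a,b)$ determines the second flip, by Lemma~\ref{lem:switch}. After undoing it, $W$ is one of the loops erased from $\gamma_a$. These loops do not overlap, so $O(\Gamma)$ of them are barriers in the last $w$ columns. This determines the first flip.

Thus $\omega'$ has $O(nk\Gamma^3)$ preimages, which proves \eqref{eq:sum}.

\emph{Conclusion.} Divide the columns between $2w$ and $\ell-w$ into blocks of length $w/2$. Each contains a barrier with probability $q_n$, independently. By Chebyshev's inequality, with probability at least $\frac34$ at least $cq_n\ell/w$ of them do. Each such block lies in the last $w$ columns of $B_x$ for at least $w/2$ values of $x$, and each $x$ arises from at most two blocks.

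If in addition the configuration is regular and $B_\ell$ is traversed, then $F_x$ occurs for at least $c'q_n\ell$ values of $x$. By \eqref{eq:sum},
\[
 \Prob(B_\ell\text{ is traversed})\le\frac14+n^{-20}+\frac{Cnk\Gamma^3}{q_n\ell}.
\]
This is at most $\frac12$ when $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Suppose first that \eqref{eq:cross} fails at some $h$. A square of side $n$ embeds in $\cC_n$. Proposition~\ref{prop:li} and a union bound over the sources then show that a block of length $n$ is traversed with probability $O(ne^{-cn/(3h)})$. So $\xi(n)\le n+1$ for all large $n$, and both claims hold.

Now assume \eqref{eq:cross}. Proposition~\ref{prop:surgery} and Lemma~\ref{lem:q} give
\begin{equation}\label{eq:xi}
 \xi(n)\le\frac{\Phi(n)^C}{n\,z_n}.
\end{equation}
The first bound of Lemma~\ref{lem:z} yields (a).

Since $q_n\le1$, Lemma~\ref{lem:q} also gives $z_n\le n^{-2}\Phi(n)^C$. Together with the second bound of Lemma~\ref{lem:z}, this shows that at least $N\Phi(N)^{-C'}$ integers $n\in[N,2N]$ satisfy $z_n\ge N^{-2}\Phi(N)^{-C'}$. For these $n$, the estimate \eqref{eq:xi} yields (b).
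\end{proof}

\end{document}
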